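\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\bc}{\mathbf c}
\newcommand{\mc}{\mathcal}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\vol}{vol}

\title[Weak coupling asymptotics in all dimensions]{Finite matrices and non-Archimedean continuation:\\ weak coupling asymptotics of the density of states in all dimensions}
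\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the integrated density of states of the operator
$$
H_\e:=-\Delta+\e V
$$
on $L^2(\R^d)$ when the energy is fixed and $\e\to0$. If $V$ is a finite sum of exponentials with arbitrary real frequencies, we prove that at every energy there is a complete asymptotic expansion in rational powers of $\e$ and integer powers of $\log\e$. Away from an explicit countable set of energies it is a power series. For smooth quasi-periodic potentials with Diophantine frequencies we obtain an asymptotic power series outside a set of energies of Hausdorff dimension zero. This settles the multidimensional case of a problem which Parnovski and Shterenberg solved on the line.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge1$, let $\e>0$ be small, and let
$$
H_\e:=-\Delta+\e V
$$
act in $L^2(\R^d)$. The potential is real valued and quasi-periodic:
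\begin{equation}\label{e:V}
V(x)=\sum_{n\in\Z^\nu}v_ne^{i\,\omega n\cdot x},\qquad \sum_n|v_n|<\infty,
\end{equation}
where $\omega:\R^\nu\to\R^d$ is linear and injective on $\Z^\nu$. We call $V$ a \emph{trigonometric polynomial} if only finitely many $v_n$ are non-zero. Any finite set of vectors in $\R^d$ generates a free abelian group, so this class contains all real finite sums of exponentials. Let $N(\lambda;\e)$ be the integrated density of states of $H_\e$. This is the right continuous function of $\lambda$ which, at its points of continuity, is the limiting number per unit volume of Dirichlet eigenvalues below $\lambda$ in large cubes. We fix $\lambda$ and ask how $N(\lambda;\e)$ behaves as $\e\to0$. Our main result is the following.

\begin{theorem}\label{t:main}
Let $V$ be a trigonometric polynomial and $\lambda\in\R$. There are rational numbers $0=r_0<r_1<\cdots$ tending to infinity and real polynomials $Q_0,Q_1,\dots$ such that for every $k$,
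\begin{equation}\label{e:main}
N(\lambda;\e)=\sum_{j=0}^{k}\e^{r_j}Q_j(\log\e)+o(\e^{r_k}),\qquad \e\to0^+.
\end{equation}
\end{theorem}

There is no arithmetic or genericity assumption on the frequencies, and no energy is excluded. Both fractional powers and logarithms do occur. In Section~\ref{s:formulate} we say where they can occur, and we treat potentials with infinitely many harmonics.

Complete expansions of $N$ are well known in a different regime, where $\e=1$ and $\lambda\to\infty$. In arbitrary dimension they were proved in~\cite{PS12} for periodic, generic quasi-periodic and certain almost periodic potentials; see~\cite{PS16} for the spectral function and~\cite{Iv} for a semiclassical version. These results do not apply at fixed energy. Indeed, a dilation turns our problem into one for $-\Delta+V(\e^{-1/2}x)$ at energy $\lambda/\e$, and this potential oscillates as fast as the waves do.

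The weak coupling regime was taken up by Parnovski and Shterenberg~\cite{PS19}. For $d=1$ they proved that
\begin{itemize}
\item[(a)] if $V$ is a trigonometric polynomial, then $N(\lambda;\e)$ has a complete expansion at every $\lambda$, in integer or half-integer powers of $\e$;
\item[(b)] if $V$ is smooth and not periodic, with Diophantine frequencies and non-vanishing Fourier coefficients, then a complete expansion exists except on an uncountable set of energies of measure zero, which they call the super-resonance set.
\end{itemize}
They deferred the case $d\ge2$ to a sequel. No multidimensional statement is formulated in~\cite{PS19} and, as far as we know, the sequel has not appeared. This leaves the following problem.

\begin{problem}\label{problem}
Let $d\ge2$. At which energies does $N(\lambda;\e)$ have a complete asymptotic expansion as $\e\to0$, and of what form?
\end{problem}

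The difference between $d=1$ and $d\ge2$ is geometric. The potential couples the plane waves with momenta $\xi+\omega n$, and perturbation theory is singular when several of these lie on the sphere of radius $\sqrt\lambda$. For $d=1$ this sphere has two points, and the gauge transform of~\cite{PS19} reduces the problem to explicit $2\times2$ matrices. For $d\ge2$ it can contain infinitely many of them. For example, let $\alpha\in\C\simeq\R^2$ be an algebraic integer of modulus one which is not a root of unity, and let $\omega\Z^\nu=\Z[\alpha]$. Then all powers of $\alpha$ are frequencies, and all lie on the unit circle.

\subsection{New methods}

On the span of the exponentials $e^{i(\xi+\omega n)\cdot x}$, the operator $H_\e$ acts as
\begin{equation}\label{e:h}
[h(\xi,\e)u](n):=|\xi+\omega n|^2u(n)+\e\sum_{n'}v_{n-n'}u(n'),\qquad u\in\ell^2(\Z^\nu).
\end{equation}
The density of states is the integral over $\xi$ of the spectral measure of $h(\xi,\e)$ at the site $n=0$. In this discussion we call $n$ resonant if $|\xi+\omega n|^2=\lambda$.

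\subsubsection{Finite models}
For any step length, the resonant sites split into finite clusters. We cut $h$ off outside a wide neighbourhood $\Lambda$ of the cluster near $0$, and obtain a matrix $h_\Lambda$ which is polynomial in $(\xi,\e)$. Its spectral projectors are semialgebraic, so their integrals over $\xi$ have expansions of the form~\eqref{e:main} by a theorem of Comte, Lion and Rolin~\cite{CLR}.

The cut changes the resolvent at the site $0$ by a high power of $\e$. To draw the same conclusion for the spectral measure, one needs to know that the spectrum does not concentrate at $\lambda$, and it is enough to know this for $h_\Lambda$. A comparison principle of this type is proved in physical space, by means of the wave equation, in~\cite[Section 4]{GPS}. Our version is in momentum space and uses resolvents.

\subsubsection{Regular energies}
Suppose that the affine hull of the resonant momenta in a cluster misses the origin. Then there is a direction in which all the resonant eigenvalues increase with $\xi$. This is a microhyperbolicity, or Mourre, condition; compare~\cite{Iv,GN}. It rules out concentration and makes the contribution of the cluster smooth in $\e$. It holds for all clusters unless $\lambda$ is the squared circumradius of a simplex of frequencies.

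\subsubsection{Continuation through finitely many scales}
At the remaining energies the obvious argument is circular. If $\Lambda$ contains $k$ resonant sites, a count of the zeros of $\det(h_\Lambda-\lambda)$ shows that the spectrum stays $\e^{2kP}$ away from $\lambda$, except for a set of $\xi$ of volume $O(\e^P)$. To use so small a gap we must enlarge $\Lambda$ by a distance of order $kP$. This brings in new resonant sites and increases $k$.

The main new step is Proposition~\ref{p:wegner}, which replaces $2kP$ by an exponent \emph{independent of $\Lambda$}. We measure the size of a Schur determinant on a ball of radius $\e^a$ by the corresponding power of $\e$. This defines a non-Archimedean valuation, and we follow it as $a$ grows from $0$ to $P$. As in Thomas's proof that Bloch bands are not flat~\cite{Th}, non-degeneracy is evident at the start, where the potential is negligible, and has to be continued from there. The number of poles is unbounded as $\Lambda$ grows, and unique continuation is known to fail for non-Archimedean limits of rational functions; see~\cite{Es}. We show that in our situation all the poles lie on a bounded number of scales. Between two of these scales we use concavity, and each of them can be crossed at a finite cost.

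\subsection{Strategy of the proof}
We first discard large momenta and compare the resolvents of $h$ and $h_\Lambda$. We then bound the resonant clusters. At regular energies a complex shift of $\xi$ gives a Taylor expansion, with constants explicit enough to pass from trigonometric polynomials to smooth potentials. At the other energies we prove Proposition~\ref{p:wegner} and apply the theorem of~\cite{CLR}.

\subsection{Formulation of further results}\label{s:formulate}

For $n\in\Z^\nu$ put $|n|:=\max_j|n_j|$.

\begin{definition}
An \emph{$R$-frame} is a linearly independent family $\theta_j=\omega n_j$, $1\le j\le r$, with $|n_j|\le R$ and $0\le r\le d$. Its \emph{circumcentre} is the vector $\bc$ in its span such that $2\bc\cdot\theta_j=|\theta_j|^2$ for all $j$; for $r=0$ it is $0$. Let $\mc C_R$ be the finite set of the numbers $|\bc|^2$ obtained from $R$-frames. The elements of $\mc C:=\bigcup_R\mc C_R$ are the \emph{critical energies}.
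\end{definition}

\begin{theorem}\label{t:regular}
Let $V$ be a trigonometric polynomial and $\lambda\in(0,\infty)\setminus\mc C$. There are $a_p\in\R$ such that for every $P$,
\begin{equation}\label{e:taylor}
N(\lambda;\e)=\sum_{p<P}a_p\e^p+O(\e^P).
\end{equation}
\end{theorem}

Let $\sigma(R)$ be the minimum of $1$ and of the volumes $|\theta_1\wedge\dots\wedge\theta_r|$ of all non-empty $R$-frames.

\begin{definition}
We call $V$ \emph{smooth} if $v_n=O(|n|^{-k})$ for every $k$. We call $\omega$ \emph{Diophantine} if there are $c,\tau>0$ with $\sigma(R)\ge cR^{-\tau}$ for all integers $R\ge1$. We write $\mc S$ for the set of $\lambda\ge0$ for which there are no $c,\tau>0$ with $\dist(\lambda,\mc C_R)\ge cR^{-\tau}$ for all integers $R\ge1$.
\end{definition}

The map $\omega$ is Diophantine if $\omega\Z^\nu$ is discrete and, by Liouville's inequality, if its entries are algebraic. By the Borel--Cantelli lemma, almost every $\omega$ is Diophantine.

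\begin{theorem}\label{t:smooth}
The set $\mc S$ has Hausdorff dimension zero. If $V$ is smooth and $\omega$ is Diophantine, then~\eqref{e:taylor} holds for every $\lambda\in(0,\infty)\setminus\mc S$.
\end{theorem}

The last two results show that neither the form of~\eqref{e:main} nor the presence of an exceptional set is due to our method.

\begin{proposition}\label{p:example}
Let $V(x)=2\cos 2x_1$. Then, for some $c_*>0$,
$$
N(1;\e)=\begin{cases}
\frac1{4\pi}+c_*\e^{3/2}+o(\e^{3/2}),&d=2,\\[3pt]
\frac1{6\pi^2}+\frac1{16\pi^2}\e^2\log\frac1\e+O(\e^2),&d=3.
\end{cases}
$$
\end{proposition}

\begin{theorem}\label{t:super}
Let $d\in\{2,3\}$ and let $V$ satisfy~\eqref{e:V}. Suppose that $\{|\omega n|:v_n\ne0\}$ is dense in $[0,\infty)$. Then for a residual set of $\lambda>0$ there is no expansion of the form~\eqref{e:main}.
\end{theorem}

\begin{remark}
We do not determine which exponents $r_j$ appear at a given critical energy. For $d=1$ this is done in~\cite{PS19}. We also make no claim about smooth potentials with non-Diophantine frequencies beyond Theorem~\ref{t:super}.
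\end{remark}

\subsection*{Outline of the paper}
Notation is fixed in Section~\ref{s:notation}, and three general tools are collected in Section~\ref{s:abstract}. Section~\ref{s:compare} contains the resolvent estimates and Section~\ref{s:geometry} the geometry of resonances. We prove Theorems~\ref{t:regular} and~\ref{t:smooth} in Section~\ref{s:regular}, and Theorem~\ref{t:main} in Section~\ref{s:critical}. Proposition~\ref{p:example} and Theorem~\ref{t:super} are proved in Section~\ref{s:sharp}, with the help of a computation made in Appendix~\ref{a:second}.

\section{Basic notation}\label{s:notation}

\subsection{Conventions}
After rescaling $\e$, we assume that $\sum|v_n|\le1$ and $0\le\e\le\frac12$. If $\lambda<0$ then $N(\lambda;\e)=0$ for small $\e$, so we fix $\lambda\ge0$. Until the end of Section~\ref{s:regular}, the positive constants $C$ and $c$ depend only on $d,\nu,\omega,\lambda$ and on any parameters shown as subscripts. For an integer $L\ge1$, we say that $V$ has \emph{degree at most $L$} if $v_n=0$ for $|n|>L$.

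\subsection{The operator in momentum space}
Write~\eqref{e:h} as $h=D(\xi)+\e W$. Here $D(\xi)$ is diagonal with entries
$$
D_n(\xi):=(\xi+\omega n)\cdot(\xi+\omega n),
$$
which we regard as polynomials in $\xi\in\C^d$, and $W=W^*$ has norm at most $1$. Let $\be_n$ be the standard basis of $\ell^2(\Z^\nu)$. For real $\xi$, let $\mu_{\xi,\e}$ be the spectral measure of $h(\xi,\e)$ for the vector $\be_0$. It is a probability measure on $[-\frac12,\infty)$. Put
$$
E(\lambda;\xi,\e):=\mu_{\xi,\e}((-\infty,\lambda]),\qquad m(z;\xi,\e):=\langle(h(\xi,\e)-z)^{-1}\be_0,\be_0\rangle .
$$
For a finite set $\Lambda\subset\Z^\nu$, let $h_\Lambda$ be the compression of $h$ to $\ell^2(\Lambda)$. If $0\in\Lambda$, we define $E_\Lambda$ and $m_\Lambda$ from $h_\Lambda$ in the same way.

We use the standard formula
\begin{equation}\label{e:N}
N(\lambda;\e)=(2\pi)^{-d}\int_{\R^d}E(\lambda;\xi,\e)\,d\xi .
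\end{equation}
To verify it, recall that $\int e^{-t\lambda}dN$ is the mean value in $x$ of the heat kernel $e^{-tH_\e}(x,x)$; see~\cite{Sh}. The absolutely convergent Dyson series shows that this mean equals $(2\pi)^{-d}\int\langle e^{-th(\xi,\e)}\be_0,\be_0\rangle d\xi$.

\subsection{Resonant sites}
For $\xi_0\in\R^d$ and $0\le\delta\le1$, put
$$
S(\xi_0,\delta):=\{n\in\Z^\nu:|D_n(\xi_0)-\lambda|\le\delta\},\qquad c_0:=\frac1{3(2+\lambda)}.
$$
If $n\notin S(\xi_0,\delta)$, then $|D_n(\xi_0)-\lambda|\ge3c_0\delta(1+D_n(\xi_0))$. If $\zeta\in\C^d$ and $|\zeta-\xi_0|\le1$, then $|D_n(\zeta)-D_n(\xi_0)|\le2|\zeta-\xi_0|(1+D_n(\xi_0))$. Hence
\begin{equation}\label{e:nonres}
|\Re D_n(\zeta)-\lambda|\ge c_0\delta\,(1+D_n(\xi_0))\qquad\text{for } n\notin S(\xi_0,\delta),\ |\zeta-\xi_0|\le c_0\delta .
\end{equation}

A \emph{$B$-chain} is a finite sequence of distinct points of $\Z^\nu$ in which consecutive points are at distance at most $B$. A set is \emph{$B$-connected} if any two of its points are joined by a $B$-chain inside it. The maximal $B$-connected subsets of a set are its \emph{$B$-components}.

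\section{Abstract technical estimates}\label{s:abstract}

For $0\le\eta\le\frac12$, let $\Gamma_\eta$ be the polygonal path with successive vertices $-1$, $-1+i$, $\lambda+i$, $\lambda+i\eta$. Its distance from $[-\frac12,\infty)$ is $\eta$. Our first tool is Pleijel's Tauberian inequality~\cite{Pl}.

\begin{lemma}\label{l:pleijel}
Let $\mu$ be a finite positive measure on $[-\frac12,\infty)$ and $m(z)=\int(t-z)^{-1}d\mu(t)$. For $0<\eta\le\frac12$ and $|\lambda'-\lambda|\le\eta$,
$$
\Big|\mu((-\infty,\lambda'])-\frac1\pi\Im\int_{\Gamma_\eta}m(z)\,dz\Big|\le3\eta\,|m(\lambda+i\eta)|.
$$
\end{lemma}

\begin{proof}
Put $x=(t-\lambda)/\eta$. Then
$$
\Im\int_{\Gamma_\eta}\frac{dz}{t-z}=\frac\pi2-\arctan x,\qquad \eta\, m(\lambda+i\eta)=\int\frac{x+i}{1+x^2}\,d\mu .
$$
Integrate the elementary inequality
$$
\Big|1_{x\le0}-\frac1\pi\Big(\frac\pi2-\arctan x\Big)+\frac{x}{\pi(1+x^2)}\Big|\le\frac1{2(1+x^2)}
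$$
against $\mu$, and use that $\mu(\{|x|\le1\})\le2\eta\Im m(\lambda+i\eta)$.
\end{proof}

The other two tools come from real algebraic geometry.

\begin{lemma}[Wongkew~\cite{Wo}]\label{l:tube}
Let $Q$ be a non-zero real polynomial on $\R^d$ of degree at most $q$, let $U$ be a ball of radius at most $1$, and let $0<r\le1$. The set of points of $U$ within distance $r$ of $Q^{-1}(0)$ has volume at most $C(d,q)\,r$.
\end{lemma}

\begin{lemma}\label{l:clr}
Let $U\subset\R^d$ be a bounded semialgebraic set and $f:U\times(0,\frac12)\to[0,1]$ a semialgebraic function. There are an integer $q\ge1$ and finitely many functions $\phi_k$, analytic near $0$, such that for small $\e>0$,
$$
\int_Uf(\xi,\e)\,d\xi=\sum_{k\ge0}\phi_k(\e^{1/q})(\log\e)^k .
$$
\end{lemma}

\begin{proof}
By~\cite{CLR} (see also~\cite{CM}), the integral is a finite sum of products of globally subanalytic functions of $\e$ and of logarithms of positive such functions. A globally subanalytic function of one variable is given near $0^+$ by a convergent Puiseux series~\cite{vdD}. This yields the formula with $\phi_k$ meromorphic at $0$. There are no poles, since the integral is bounded.
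\end{proof}

\section{Comparison with finite matrices}\label{s:compare}

In this section $V$ has degree at most $L$. We begin by removing large momenta.

\begin{lemma}\label{l:tail}
There is $C_1=C_1(\omega,\lambda)$ such that for every integer $P\ge d$,
$$
\int_{|\xi|\ge C_1PL}E(\lambda+1;\xi,\e)\,d\xi\le C_P\,\e^P .
$$
\end{lemma}

\begin{proof}
Let $\Pi=1_{(-\infty,\lambda+1]}(h)$. Then $(D_n-h)\Pi\be_n=-\e\Pi W\be_n$. If $C_1$ is large, $|\xi|\ge C_1PL$ and $|n|\le PL$, then $D_n-\lambda-1\ge|\xi|^2/2$. Therefore
$$
\|\Pi\be_n\|\le2\e|\xi|^{-2}\max_{|n'-n|\le L}\|\Pi\be_{n'}\| .
$$
Applying this $P$ times gives $E(\lambda+1;\xi,\e)=\|\Pi\be_0\|^2\le(2\e|\xi|^{-2})^{2P}$.
\end{proof}

Next we show that a non-resonant layer screens the site $0$ from everything beyond it.

\begin{lemma}\label{l:local}
Let $K\subset\Z^\nu$ be a finite set containing $0$, let $J\ge1$ be an integer, and put $\Lambda=\{n:\dist(n,K)\le JL\}$. Suppose that $0<\delta\le1$ and $\Lambda\cap S(\xi_0,\delta)\subset K$. Then for real $\xi$ with $|\xi-\xi_0|\le c_0\delta$, for $0<\eta\le\frac12$ and for $z\in\Gamma_\eta$,
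$$
|m(z;\xi,\e)-m_\Lambda(z;\xi,\e)|\le\eta^{-2}\Big(\frac{\e}{c_0\delta}\Big)^J .
$$
\end{lemma}

\begin{proof}
For $n\in\Lambda\setminus K$ we have $|D_n(\xi)-z|\ge c_0\delta$. This follows from~\eqref{e:nonres} if $\Re z=\lambda$, and from $\dist(z,[0,\infty))\ge1$ on the rest of $\Gamma_\eta$. Let $u=(h_\Lambda-z)^{-1}\be_0$, extended by zero, so that $\|u\|\le\eta^{-1}$. Let $u_j$ be its restriction to $\{\dist(n,K)>jL\}$; in particular $u_{-1}=u$. On $\Lambda\setminus K$ we have $(D_n-z)u(n)=-\e(Wu)(n)$, so
$$
\|u_j\|\le\frac{\e}{c_0\delta}\|u_{j-1}\|,\qquad j\ge0 .
$$
Finally, $(h-z)u-\be_0=\e1_{\Z^\nu\setminus\Lambda}Wu_{J-1}$, and $\|(h-z)^{-1}\|\le\eta^{-1}$.
\end{proof}

The last lemma of this section bounds the resolvent at complex momenta. Its constants do not depend on $\Lambda$ or $L$.

\begin{lemma}\label{l:shift}
Let $\Lambda$ be finite and $0<\delta\le1$. Suppose that $\gamma\in\R^d$ is a unit vector with
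\begin{equation}\label{e:direction}
\gamma\cdot(\xi_0+\omega n)\ge\delta\qquad\text{for all }n\in\Lambda\cap S(\xi_0,\delta).
\end{equation}
Let $\xi$ be real, $|\xi-\xi_0|\le c_0\delta/2$, $0<s\le c_0\delta/2$, $0\le\e\le c\delta^2$, $\Re z=\lambda$ and $\Im z\ge0$. Then
$$
\|(h_\Lambda(\xi-is\gamma,\e)-z)^{-1}\|\le\frac{C}{\delta s}.
$$
\end{lemma}

\begin{proof}
Let $f=(h_\Lambda(\xi-is\gamma,\e)-z)u$. Write $u=u'+u''$, where $u'$ is the restriction of $u$ to $S(\xi_0,\delta)$. By~\eqref{e:nonres},
$$
\|(1+D(\xi_0))u''\|\le(c_0\delta)^{-1}(\|f\|+\e\|u\|).
$$
Since $W$ is self-adjoint, \eqref{e:direction} gives
\begin{align*}
-\Im\langle f,u\rangle&=2s\sum_n\gamma\cdot(\xi+\omega n)|u(n)|^2+\Im z\,\|u\|^2\\
&\ge s\delta\|u'\|^2-4s\|(1+D(\xi_0))u''\|^2 .
\end{align*}
Combining the two estimates, we obtain
$$
s\delta\|u\|^2\le\|f\|\|u\|+Cs\delta^{-2}\big(\|f\|^2+\e^2\|u\|^2\big).
$$
For $\e\le c\delta^2$ the last term is absorbed by the left-hand side. Since $s\le\delta\le1$, it follows that $\|u\|\le C(\delta s)^{-1}\|f\|$.
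\end{proof}

\section{The geometry of resonances}\label{s:geometry}

We write $y_{\mc V}$ for the orthogonal projection of $y\in\R^d$ onto a subspace $\mc V$.

\begin{lemma}\label{l:centre}
There is $C_2=C_2(d,\lambda)\ge1$ with the following property. Let $\theta_j=\omega n_j$ be an $R$-frame with span $\mc V$ and circumcentre $\bc$. If $n$ and all the points $n+n_j$ belong to $S(\xi_0,\delta)$, then
$$
|(\xi_0+\omega n)_{\mc V}+\bc|\le C_2\,\delta/\sigma(R).
$$
\end{lemma}

\begin{proof}
Subtracting the resonance conditions for $n$ and $n+n_j$ gives $|((\xi_0+\omega n)_{\mc V}+\bc)\cdot\theta_j|\le\delta$. Each $\theta_j$ joins two points of the ball of radius $\sqrt{\lambda+1}$. Hence the basis of $\mc V$ dual to $\theta_1,\dots,\theta_r$ consists of vectors of length at most $(2\sqrt{\lambda+1})^{r-1}/\sigma(R)$.
\end{proof}

Bounds on chains of nearly resonant lattice points go back to Bourgain; see~\cite{Bo}. Related constructions for almost periodic operators are in~\cite[Section 5]{PS12}. The version below requires no discreteness of $\omega\Z^\nu$ or of its intersections with subspaces.

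\begin{lemma}\label{l:chain}
There is an integer $\kappa=\kappa(d,\nu)$ such that the following holds. Let $B\ge2$ be an integer, $R=B^\kappa$, and $0\le\delta<\sigma(R)^2/(2C_2)$. Then every $B$-connected subset of $S(\xi_0,\delta)$ has diameter at most $R$.
\end{lemma}

\begin{proof}
Put $\ell_0=1$ and $\ell_r=\ell_{r-1}+(2B\ell_{r-1}+1)^{\nu r}$. Choose $\kappa$ so that $B\ell_d\le B^\kappa$ for all $B\ge2$. The span of a chain $(n_j)$ will mean the span of the vectors $\omega(n_j-n_k)$. It suffices to show that a $B$-chain in $S(\xi_0,\delta)$ whose span has dimension at most $r$ has at most $\ell_r$ points. For $r=0$ this is the injectivity of $\omega$ on $\Z^\nu$.

Assume the claim for $r-1$, and suppose that the chain $n_0,\dots,n_{\ell_r}$ has span $\mc V$ of dimension at most $r$. Any $\ell_{r-1}+1$ consecutive points have a span of dimension $r$, which must be $\mc V$. Thus, for each $0\le j\le\ell_r-\ell_{r-1}$, we can choose an $r$-tuple of differences $n_{j+k}-n_j$, with $1\le k\le\ell_{r-1}$, which $\omega$ maps to a basis of $\mc V$. There are at most $(2B\ell_{r-1}+1)^{\nu r}=\ell_r-\ell_{r-1}$ such tuples, so two indices $j\ne j'$ receive the same one. As $\omega(n_j-n_{j'})\in\mc V$, Lemma~\ref{l:centre} gives
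$$
|\omega(n_j-n_{j'})|\le2C_2\delta/\sigma(R)<\sigma(R).
$$
This contradicts the definition of $\sigma(R)$, because $0<|n_j-n_{j'}|\le R$.
\end{proof}

Let $K$ be a non-empty $B$-connected subset of $S(\xi_0,\delta)$, and let $\mc V$ be the span of $\omega(K-K)$. The vector
$$
y_K:=(\xi_0+\omega n)_{\mc V^\perp},\qquad n\in K,
$$
does not depend on $n$. If $y_K\ne0$, then $\gamma=y_K/|y_K|$ satisfies
\begin{equation}\label{e:gamma}
\gamma\cdot(\xi_0+\omega n)=|y_K|\qquad\text{for all }n\in K .
\end{equation}
We call $K$ \emph{critical} if $y_K=0$. Put $g(R):=\min(1,\dist(\lambda,\mc C_R))$.

\begin{lemma}\label{l:clusters}
Let $B\ge2$ be an integer and $R=B^\kappa$.
\begin{itemize}
\item[(i)] There is $c_1=c_1(d,\lambda)\in(0,1/(2C_2))$ such that, if $0<\delta\le c_1\sigma(R)^2g(R)$, then $|y_K|\ge\delta$ for every non-empty $B$-connected $K\subset S(\xi_0,\delta)$.
\item[(ii)] Only finitely many $B$-components of $S(\xi_0,0)$ are critical.
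\end{itemize}
\end{lemma}

\begin{proof}
Let $n\in K$. By Lemma~\ref{l:chain}, $\omega(K-n)$ contains an $R$-frame which spans $\mc V$. Let $\bc$ be its circumcentre. In case (i), Lemma~\ref{l:centre} gives
$$
|y_K|^2=D_n(\xi_0)-|(\xi_0+\omega n)_{\mc V}|^2=\lambda-|\bc|^2+O(\delta/\sigma(R)).
$$
Since $|\lambda-|\bc|^2|\ge g(R)$, we get $|y_K|^2\ge g(R)/2\ge\delta^2$ when $c_1$ is small. In case (ii), if $K$ is critical, the same lemma gives $\xi_0+\omega n=-\bc$. There are finitely many possibilities for $\bc$, and $\bc$ determines $n$.
\end{proof}

\section{Computing the density of states at regular energies}\label{s:regular}

\subsection{Trigonometric polynomials}

\begin{proposition}\label{p:regular}
Let $V$ have degree at most $L$, let $\lambda\in(0,\infty)\setminus\mc C$, and let $P\ge d$ be an integer. Put $R=(6PL)^\kappa$ and $\delta=c_1\sigma(R)^2g(R)$. There are $a_0,\dots,a_{P-1}\in\R$ such that for $0<\e\le c\delta^2$ and $|\lambda'-\lambda|\le\e^P$,
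$$
\Big|N(\lambda';\e)-\sum_{p<P}a_p\e^p\Big|\le C_PL^d\delta^{-4P}\e^P .
$$
\end{proposition}

\begin{proof}
Put $r=c_0\delta/2$. Choose at most $C_P(L/r)^d$ smooth functions $\chi_k\ge0$, supported in balls $\{|\xi-\xi_k|\le r\}$, such that $|\partial^\alpha\chi_k|\le C_\alpha r^{-|\alpha|}$, $\sum\chi_k\le1$, and $\sum\chi_k=1$ on $\{|\xi|\le C_1PL\}$.

Let $J=3P$. Let $K_k$ be the $JL$-component of $0$ in $S(\xi_k,\delta)\cup\{0\}$, and let $\Lambda_k=\{n:\dist(n,K_k)\le JL\}$. The set
$$
\Lambda_k\cap S(\xi_k,\delta)=K_k\cap S(\xi_k,\delta)
$$
is empty or $2JL$-connected. Hence $\Lambda_k$ is finite by Lemma~\ref{l:chain}. By Lemma~\ref{l:clusters}(i) and~\eqref{e:gamma}, there is a unit vector $\gamma_k$ for which~\eqref{e:direction} holds at $\xi_k$. Define
$$
F(z,\e):=(2\pi)^{-d}\sum_k\int\chi_k(\xi)\,m_{\Lambda_k}(z;\xi,\e)\,d\xi .
$$
We claim that
\begin{equation}\label{e:F}
|\partial_\e^pF(z,\e)|\le C_PL^d\delta^{-2p-2},\qquad 0\le p\le P,\quad z\in\Gamma_0\setminus\{\lambda\},\quad 0\le\e\le c\delta^2 .
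\end{equation}
This is clear on the first two edges of $\Gamma_0$, which stay at distance at least $\frac12$ from the spectrum. Let $\Re z=\lambda$ and $\Im z>0$, and put
$$
\Phi(s):=\int\chi_k(\xi)\,\partial_\e^pm_{\Lambda_k}(z;\xi-is\gamma_k,\e)\,d\xi,\qquad 0\le s\le r .
$$
By Lemma~\ref{l:shift}, $\Phi$ is smooth on $[0,r]$ and the second factor of the integrand is bounded by $p!\,(C/\delta s)^{p+1}$. This factor is holomorphic in the momentum. Each derivative in $s$ can therefore be replaced by $-i\gamma_k\cdot\nabla_\xi$ and moved onto $\chi_k$, which gives
$$
|\Phi^{(j)}(s)|\le C_P\,r^{d-j}(\delta s)^{-p-1},\qquad j\le p+2 .
$$
Taylor's formula at $s=r$ now yields
$$
|\Phi(0)|\le\sum_{j\le p+1}r^j|\Phi^{(j)}(r)|+\int_0^rs^{p+1}|\Phi^{(p+2)}(s)|\,ds\le C_P\,r^d(\delta r)^{-p-1}.
$$
Summation over $k$ proves~\eqref{e:F}.

Apply Lemma~\ref{l:pleijel} with $\eta=\e^P$ to $\mu=(2\pi)^{-d}\sum_k\int\chi_k(\xi)\mu_{\xi,\e}\,d\xi$. By Lemma~\ref{l:local}, the Stieltjes transform of $\mu$ differs from $F$ on $\Gamma_\eta$ by at most $C_PL^d\delta^{-3P}\e^P$. By~\eqref{e:N} and Lemma~\ref{l:tail}, $\mu((-\infty,\lambda'])$ differs from $N(\lambda';\e)$ by at most $C_P\e^P$. The case $p=0$ of~\eqref{e:F} controls both the error in Lemma~\ref{l:pleijel} and the integral over $\Gamma_0\setminus\Gamma_\eta$. Thus
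$$
\Big|N(\lambda';\e)-\frac1\pi\Im\int_{\Gamma_0}F(z,\e)\,dz\Big|\le C_PL^d\delta^{-3P}\e^P .
$$
It remains to expand the integral at $\e=0$, using~\eqref{e:F}.
\end{proof}

Asymptotic coefficients are unique, so the $a_p$ do not depend on $P$. This proves Theorem~\ref{t:regular}.

\subsection{Smooth potentials}
We truncate the potential and glue the resulting expansions along overlapping intervals, as in~\cite[Section 3]{PS12}.

\begin{proof}[Proof of Theorem~\ref{t:smooth}]
We have $\#\mc C_R\le CR^{\nu d}$. For every $\tau$, each point of $\mc S$ lies within $R^{-\tau}$ of $\mc C_R$ for infinitely many integers $R$. Hence $\mc S$ has dimension at most $(\nu d+1)/\tau$ for every $\tau$.

Let $\lambda\notin\mc S$. Let $V_L$ be the part of the sum~\eqref{e:V} with $|n|\le L$, and let $N_L$ and $a_p(L)$ be the corresponding density of states and coefficients. In Proposition~\ref{p:regular} we now have $\delta\ge c_PL^{-b_0}$, with $b_0$ independent of $P$ and $L$. So there is $b\ge1$, independent of $P$ and $L$, such that
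$$
\Big|N_L(\lambda';\e)-\sum_{p<P}a_p(L)\e^p\Big|\le C_P(L^b\e)^P,\qquad 0<\e\le c_PL^{-b},\quad|\lambda'-\lambda|\le\e^P .
$$
Let $L$ be a power of $2$ and $I_L=[(4L)^{-2b},L^{-2b}]$. If $L$ is large in terms of $P$ and $V$, then $\|V-V_L\|_\infty\le\e^P$ for $\e\in I_L$. By the min-max principle, $N(\lambda;\e)$ then lies between the two numbers $N_L(\lambda\pm\e^P;\e)$. Therefore
\begin{equation}\label{e:glue}
\Big|N(\lambda;\e)-\sum_{p<P}a_p(L)\e^p\Big|\le C_PL^{-bP},\qquad\e\in I_L .
\end{equation}
Compare~\eqref{e:glue} for $L$ and $2L$ on $I_L\cap I_{2L}=L^{-2b}[4^{-2b},2^{-2b}]$. All norms on polynomials of degree less than $P$ are equivalent, so
$$
|a_p(L)-a_p(2L)|\le C_PL^{2bp-bP}.
$$
Since $P$ is arbitrary, $a_p(L)$ converges to a limit $a_p$ faster than any power of $L^{-1}$. Every small $\e$ belongs to some $I_L$, so~\eqref{e:glue} gives $N(\lambda;\e)=\sum_{p<P}a_p\e^p+O(\e^{P/2})$ for all $P\ge d$. This implies~\eqref{e:taylor}.
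\end{proof}

\section{Computing the density of states at critical energies}\label{s:critical}

In this section $V$ has degree at most $L$, and $\lambda\ge0$ is arbitrary. Constants may now depend on all the data except $\e$ and $\xi$, unless we say otherwise.

\begin{proposition}\label{p:wegner}
Let $\xi_0\in\R^d$ and let $P\ge1$ be an integer. There is an integer $M\ge1$ with the following property. For every non-empty finite $\Lambda\subset\Z^\nu$ there is an open ball $U$ centred at $\xi_0$ such that
$$
\vol\{\xi\in U:\dist(\lambda,\spec h_\Lambda(\xi,\e))<\e^M\}=O(\e^P),\qquad\e\to0^+ .
$$
\end{proposition}

The ball and the implied constant depend on $\Lambda$. What matters is that $M$ does not.

We first introduce the objects which are independent of $\Lambda$. Put $S=S(\xi_0,0)$ and $B=2PL$, and call the $B$-components of $S$ \emph{clusters}. By Lemmas~\ref{l:chain} and~\ref{l:clusters}(ii), the union $Z_0$ of the critical clusters is finite. For a non-critical cluster $K$, put
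$$
T_K:=\{n:\dist(n,K)\le PL\}.
$$
These sets are disjoint, satisfy $T_K\cap S=K$, and have diameter at most $B^\kappa+B$. Put
$$
R_0:=B^\kappa+B+L,\qquad k_0:=\#Z_0 .
$$

Now fix $\Lambda$. Choose $\delta\in(0,1]$ so small that $\Lambda\cap S(\xi_0,\delta)=\Lambda\cap S$, and that $|y_K|\ge\delta$ for every non-critical cluster $K$ which meets $\Lambda$. Let $U=\{\xi\in\R^d:|\xi-\xi_0|<c_0\delta/4\}$. For $X\subset\Lambda$ put
$$
A_X:=h_X(\xi,\e)-\lambda .
$$
We regard $A_X$ as a matrix over the field $\C(\xi,\e)$ of rational functions. Its determinant is a polynomial of degree $2\#X$ with top order part $(\xi\cdot\xi)^{\#X}$, so $A_X$ is invertible over this field. We put $\det A_\emptyset=1$.

\subsection{Valuations}
Fix sequences $\xi_j\in U$ and $\e_j\to0^+$, and a non-principal ultrafilter $\mc U$ on the set of indices. For $Q\in\C[\xi,\e]$ and $0\le a\le P$, define numbers in $[0,\infty]$ by
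$$
w(Q):=\lim_{\mc U}\frac{\log|Q(\xi_j,\e_j)|}{\log\e_j},\qquad
w_a(Q):=\lim_{\mc U}\frac{\log\sup_{y\in\R^d,\,|y|\le1}|Q(\xi_j+\e_j^ay,\e_j)|}{\log\e_j}.
$$
The $w_a$ are the Gauss valuations of non-Archimedean analysis~\cite{Be}. We need only the following elementary properties.

All norms on the polynomials in $y$ of bounded degree are equivalent. Therefore $w_a(Q)$ does not change if the ball $\{|y|\le1\}$ is translated by a fixed complex vector, and
\begin{equation}\label{e:gauss}
w_a(Q)=\min_\alpha\big(w(\partial_\xi^\alpha Q)+a|\alpha|\big).
\end{equation}
By compactness, the norm of a product of two such polynomials is comparable to the product of their norms. Thus
$$
w_a(QQ')=w_a(Q)+w_a(Q'),\qquad w_a(Q+Q')\ge\min(w_a(Q),w_a(Q')).
$$
If $Q\ne0$, some $\partial_\xi^\alpha Q$ is a non-zero polynomial in $\e$ alone, so $w_a(Q)<\infty$. By~\eqref{e:gauss}, the function $a\mapsto w_a(Q)$ is then continuous, concave and piecewise affine, with slopes between $0$ and $\deg Q$.

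We extend $w_a$ to $\C(\xi,\e)$ by $w_a(Q/Q')=w_a(Q)-w_a(Q')$. For a matrix or a vector, $w_a$ denotes the minimum over the entries, so that $w_a(AA')\ge w_a(A)+w_a(A')$. We have $w_a(\e)=1$. From~\eqref{e:nonres} and~\eqref{e:gauss},
\begin{equation}\label{e:units}
w_a(D_n-\lambda)=0\quad\text{for }n\in\Lambda\setminus S,\qquad w_0(\det A_X)=0\quad\text{for }X\subset\Lambda .
\end{equation}

The next lemma is the reason why only boundedly many scales appear.

\begin{lemma}\label{l:scales}
For every $q$ there is an integer $k_q$, depending only on $q$ and $d$, such that $[0,P]$ splits into at most $k_q$ intervals on each of which $a\mapsto w_a(Q)$ is affine for \emph{all} non-zero $Q\in\C[\xi,\e]$ of degree at most $q$.
\end{lemma}

\begin{proof}
Let $\mc P$ be the space of polynomials of degree at most $q$. The sets $\{Q\in\mc P:w(Q)\ge t\}$, $t\in\R$, are nested linear subspaces. Hence $w$ takes at most $\dim\mc P$ finite values on $\mc P$. The space $\mc P$ is closed under differentiation. So by~\eqref{e:gauss}, every corner of every function $a\mapsto w_a(Q)$ lies at a point $(t-t')/k$, where $t$ and $t'$ are two of these values and $1\le k\le q$. We can take $k_q=q(\dim\mc P)^2+1$.
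\end{proof}

\subsection{Away from the critical clusters}

\begin{lemma}\label{l:exterior}
Let $X\subset\Lambda\setminus Z_0$ and $0\le a\le P$. Then
\begin{gather}
w_a\big(A_X^{-1}(n,n')\big)\ge\frac{|n-n'|}{R_0}-P-1,\qquad n,n'\in X,\label{e:decay}\\
w_a(\det A_X)=\sum_Kw_a(\det A_{X\cap T_K}),\label{e:factor}
\end{gather}
where the sum is over the non-critical clusters.
\end{lemma}

\begin{proof}
Let $T=X\cap T_K$ be non-empty. We first show that
\begin{equation}\label{e:block}
w_a(A_T^{-1})\ge-a\ge-P .
\end{equation}
By continuity we may assume that $a>0$. By~\eqref{e:gamma} and the choice of $\delta$, there is a unit vector $\gamma$ such that~\eqref{e:direction} holds for $T$. Apply Lemma~\ref{l:shift} with $s=\e_j^a$ and $z=\lambda$, for large $j$. It shows that every cofactor $Q$ of $A_T$ satisfies $|Q|\le C\e_j^{-a}|\det A_T|$ at all the points $(\xi_j+\e_j^a(y-i\gamma),\e_j)$ with $y$ real and $|y|\le1$. Taking suprema over $y$ gives~\eqref{e:block}.

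The columns of $A_T^{-1}$ satisfy
$$
(D_n-\lambda)A_T^{-1}\be_n=\be_n-\e\sum_{n'\in T}v_{n'-n}A_T^{-1}\be_{n'} .
$$
By~\eqref{e:units}, \eqref{e:block} and induction on $k\ge1$, we get $w_a(A_T^{-1}\be_n)\ge\min(0,k-P)$ whenever $\dist(n,K)>(k-1)L$. In particular,
\begin{equation}\label{e:outer}
w_a(A_T^{-1}\be_n)\ge0\qquad\text{if }n\in T\text{ is within distance $L$ of }\Z^\nu\setminus T_K .
\end{equation}

Partition $X$ into the blocks $X\cap T_K$ and the remaining single sites. The single sites are not in $S$, so their diagonal entries $D_n-\lambda+\e v_0$ have valuation $0$. Write $A_X=A'+\e W'$, where $A'$ is the block diagonal part, and put $Y=\e(A')^{-1}W'$. By~\eqref{e:outer}, $w_a(Y)\ge1$. It follows that $w_a(\det(1+Y))=0$ and, by Cramer's rule, that $w_a((1+Y)^{-1})\ge0$. Since $A_X=A'(1+Y)$, this proves~\eqref{e:factor}. Moreover, for every $k\ge0$,
$$
A_X^{-1}=\sum_{l<k}(-Y)^l(A')^{-1}+(1+Y)^{-1}(-Y)^k(A')^{-1}.
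$$
The entries of $Y$ and $(A')^{-1}$ vanish at distance greater than $R_0$ from the diagonal. Let $k$ be the largest integer with $kR_0<|n-n'|$, or $k=0$ if $n=n'$. Then the sum does not contribute to the entry $(n,n')$, and the last term has valuation at least $k-P$. This proves~\eqref{e:decay}.
\end{proof}

\subsection{Continuation through the scales}

\begin{lemma}\label{l:continue}
There is an integer $M_0\ge1$, depending only on $d,\nu,P,R_0$ and $k_0$, such that $w_P(A_\Lambda^{-1})\ge-M_0$.
\end{lemma}

\begin{proof}
Put $Z=Z_0\cap\Lambda$ and $X=\Lambda\setminus Z$. If $Z$ is empty, the claim follows from~\eqref{e:decay}. Otherwise, for $X'\subset X$ consider the Schur complement
$$
\Sigma_{X'}:=A_Z-\e^2\,1_ZW1_{X'}A_{X'}^{-1}1_{X'}W1_Z,\qquad \det\Sigma_{X'}=\frac{\det A_{Z\cup X'}}{\det A_{X'}} .
$$
It is a matrix of size at most $k_0$, and $w_a(\Sigma_{X'})\ge-P$ by~\eqref{e:decay}.

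For $\rho\ge L$, let $X_\rho=\{n\in X:\dist(n,Z)\le\rho\}$. If $n,n'\in X_L$, the resolvent identity gives
$$
A_X^{-1}(n,n')-A_{X_\rho}^{-1}(n,n')=-\e\sum_{l\in X_\rho}\ \sum_{l'\in X\setminus X_\rho}A_{X_\rho}^{-1}(n,l)\,v_{l-l'}\,A_X^{-1}(l',n').
$$
Here $|l'-n'|>\rho-L$. Hence~\eqref{e:decay} yields $w_a(\Sigma_X-\Sigma_{X_\rho})\ge\rho/R_0-2P$. Expanding the determinants, we obtain
\begin{equation}\label{e:approx}
w_a(\det\Sigma_X-\det\Sigma_{X_\rho})\ge\rho/R_0-(k_0+1)P,\qquad0\le a\le P .
\end{equation}

Put $f(a)=w_a(\det\Sigma_X)$ and $f_\rho(a)=w_a(\det\Sigma_{X_\rho})$. These functions are continuous and piecewise affine, and $f(0)=0$ by~\eqref{e:units}. The slopes of $f_\rho$ are at most
\begin{equation}\label{e:slope}
\deg\det A_{Z\cup X_\rho}\le2k_0(2\rho+1)^\nu .
\end{equation}
By~\eqref{e:factor},
$$
f(a)=w_a(\det A_\Lambda)-\sum_Kw_a(\det A_{X\cap T_K}).
$$
The first term is concave. The sum may have arbitrarily many terms, but each polynomial in it has degree at most $q:=2(2R_0+1)^\nu$. By Lemma~\ref{l:scales}, there are points $0=a_0<\dots<a_k=P$, with $k\le k_q$, such that $f$ is concave on each interval $[a_l,a_{l+1}]$.

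Define integers $t_l$ and $\rho_l$ by
$$
t_0=0,\qquad \rho_l=R_0\big(t_l+(k_0+1)P+1\big),\qquad t_{l+1}=t_l+2Pk_0(2\rho_l+1)^\nu .
$$
We claim that $f(a_l)\le t_l$ for $0\le l\le k$. This holds for $l=0$. If it holds for some $l<k$, then $f<t_l+1$ near $a_l$. For $\rho=\rho_l$ the right-hand side of~\eqref{e:approx} equals $t_l+1$. So the ultrametric inequality gives $f=f_{\rho_l}$ near $a_l$. By~\eqref{e:slope}, the right derivative of $f$ at $a_l$ is at most $2k_0(2\rho_l+1)^\nu$. By concavity, this bounds the slope of $f$ on all of $[a_l,a_{l+1}]$. Hence $f(a_{l+1})\le t_{l+1}$, and the claim follows.

In particular $f(P)\le t_{k_q}$, and Cramer's rule gives $w_P(\Sigma_X^{-1})\ge-t_{k_q}-(k_0-1)P$. With the projections omitted, the four blocks of $A_\Lambda^{-1}$ are
$$
\Sigma_X^{-1},\quad -\e\Sigma_X^{-1}WA_X^{-1},\quad -\e A_X^{-1}W\Sigma_X^{-1},\quad A_X^{-1}+\e^2A_X^{-1}W\Sigma_X^{-1}WA_X^{-1}.
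$$
By~\eqref{e:decay}, the lemma holds with $M_0=t_{k_q}+(k_0+2)P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:wegner}]
Put $M=M_0+1$. We claim that for small $\e$, every closed real ball of radius $\e^P$ centred in $U$ contains a point at which
\begin{equation}\label{e:good}
\dist(\lambda,\spec h_\Lambda(\xi,\e))\ge\e^M .
\end{equation}
Suppose not. Then there are $\e_j\to0^+$ and centres $\xi_j\in U$ for which the claim fails. Use these sequences to define the valuations. Let $\xi_j'$ be a point of the $j$-th ball at which $|\det A_\Lambda(\cdot,\e_j)|$ is largest; this maximum is not zero. By Lemma~\ref{l:continue}, for a set of indices $j$ belonging to $\mc U$, all cofactors of $A_\Lambda(\xi_j',\e_j)$ are bounded by $\e_j^{-M_0-1/2}|\det A_\Lambda(\xi_j',\e_j)|$. For large such $j$,
$$
\|A_\Lambda(\xi_j',\e_j)^{-1}\|\le\#\Lambda\cdot\e_j^{-M_0-1/2}\le\e_j^{-M}.
$$
Thus~\eqref{e:good} holds at $\xi_j'$, a contradiction.

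By the claim and the intermediate value theorem, each $\xi\in U$ which violates~\eqref{e:good} is within $\e^P$ of a point where~\eqref{e:good} is an equality. Such a point is a zero of $\det(A_\Lambda^2-\e^{2M})$, which is a real polynomial in $\xi$ of degree $4\#\Lambda$. Lemma~\ref{l:tube} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Fix an integer $P\ge d$. For $\xi_0\in\R^d$, let $M$ be given by Proposition~\ref{p:wegner}, and put $J=2M+3P$. Let $K$ be the $JL$-component of $0$ in $S(\xi_0,0)\cup\{0\}$. Its intersection with $S(\xi_0,0)$ is empty or $2JL$-connected, so $K$ is finite by Lemma~\ref{l:chain}. Put $\Lambda=\{n:\dist(n,K)\le JL\}$. Notice that $\Lambda$ is chosen after $M$.

For small $\delta>0$ we have $\Lambda\cap S(\xi_0,\delta)\subset K$. Let $U$ be the ball from Proposition~\ref{p:wegner}, shrunk so that its radius is at most $c_0\delta$, and put $\eta=\e^{M+P}$. By Lemma~\ref{l:local},
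$$
m(z;\xi,\e)-m_\Lambda(z;\xi,\e)=O(\e^P)\qquad\text{uniformly for }\xi\in U,\ z\in\Gamma_\eta .
$$
If $\xi\in U$ satisfies~\eqref{e:good}, then $\eta|m_\Lambda(\lambda+i\eta)|\le\e^P$, and hence $\eta|m(\lambda+i\eta)|=O(\e^P)$. Applying Lemma~\ref{l:pleijel} to the spectral measures of both $h$ and $h_\Lambda$, we find that $E-E_\Lambda=O(\e^P)$ uniformly for such $\xi$. The other points of $U$ form a set of volume $O(\e^P)$, on which $|E-E_\Lambda|\le1$. Thus
$$
\int_U|E(\lambda;\xi,\e)-E_\Lambda(\lambda;\xi,\e)|\,d\xi=O(\e^P).
$$

Finitely many of the balls $U$ cover $\{|\xi|\le C_1PL\}$. Split this compact ball into semialgebraic sets $U_k$, each contained in one of them, and let $\Lambda_k$ be the corresponding finite sets. By~\eqref{e:N} and Lemma~\ref{l:tail},
$$
N(\lambda;\e)=(2\pi)^{-d}\sum_k\int_{U_k}E_{\Lambda_k}(\lambda;\xi,\e)\,d\xi+O(\e^P).
$$
For a Hermitian matrix $A$, the projector $\Pi=1_{(-\infty,0]}(A)$ is characterised by
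$$
\Pi=\Pi^*=\Pi^2,\qquad A\Pi=\Pi A\le0,\qquad A(1-\Pi)+\Pi>0 .
$$
By the Tarski--Seidenberg theorem, $E_{\Lambda_k}(\lambda;\xi,\e)$ is therefore a semialgebraic function of $(\xi,\e)$. Lemma~\ref{l:clr} now shows that, up to an error $o(\e^{P-1})$, $N(\lambda;\e)$ is a finite linear combination of functions $\e^r(\log\e)^k$ with $r\in\mathbb Q\cap[0,P-1]$ and $k\ge0$. No non-trivial combination of these functions is $o(\e^{P-1})$. Hence the combinations obtained for different $P$ are truncations of a single series, and this is~\eqref{e:main}. \qed

\section{Sharpness of the main theorems}\label{s:sharp}

\begin{proof}[Proof of Proposition~\ref{p:example}]
Let $\lambda_1(k)\le\lambda_2(k)\le\cdots$, $k\in[-1,1]$, be the Bloch eigenvalues of $-\partial_x^2+2\e\cos2x$. They are even in $k$. Separation of variables gives
$$
N(1;\e)=\beta_d\sum_j\int_0^1(1-\lambda_j(k))_+^{(d-1)/2}\,dk,\qquad\beta_2=\frac1{\pi^2},\quad\beta_3=\frac1{4\pi^2}.
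$$
Put $k=1-t$ with $t\in[0,1]$. The unperturbed eigenvalues other than $(1\mp t)^2$ are at least $4$. We eliminate them by a Schur complement. Uniformly in $t$, the eigenvalues below $2$ then differ by $O(\e^2)$ from the corresponding eigenvalues $1+t^2\mp\sqrt{4t^2+\e^2}$ of the remaining $2\times2$ matrix. So for small $\e$ only $\lambda_1$ contributes, and
$$
N(1;\e)=\beta_d\int_0^1\big(\sqrt{4t^2+\e^2}-t^2\big)^{(d-1)/2}dt+O(\e^2).
$$
For $d=3$ the integral equals $\frac23+\frac14\e^2\log\frac1\e+O(\e^2)$. For $d=2$, subtract its value $\pi/4$ at $\e=0$ and substitute $t=\e u$. By dominated convergence, the difference divided by $\e^{3/2}$ tends to $\int_0^\infty\big((4u^2+1)^{1/4}-(2u)^{1/2}\big)du\in(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:super}]
Put
\begin{equation}\label{e:Theta}
\Theta(\lambda,\e):=\e^{-2}\big(N(\lambda;\e)-N(\lambda-\e v_0;0)\big).
\end{equation}
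For bounded potentials and $d\le3$ the integrated density of states is continuous~\cite{BK}, so $\Theta$ is continuous in $\lambda$. By Lemma~\ref{l:second} below, $\Theta(\cdot,\e)$ converges in the sense of distributions on $(0,\infty)$ to a function $\Theta_0$. This function is a sum of non-negative terms, and if $v_n\ne0$ the $n$-th term is essentially unbounded near $|\omega n|^2/4$. By our assumption, $\Theta_0$ is essentially unbounded on every interval.

For $j\ge3$, consider the open sets
\begin{align*}
O_j^+&:=\{\lambda>0:\Theta(\lambda,\e)>j\text{ for some }\e<1/j\},\\
O_j^-&:=\{\lambda>0:|\Theta(\lambda,\e)|<\log\log(1/\e)\text{ for some }\e<1/j\}.
\end{align*}
Both are dense. Indeed, on an interval disjoint from $O_j^+$ we would have $\Theta_0\le j$. On an interval disjoint from $O_j^-$, each function $\Theta(\cdot,\e)$ with $\e<1/j$ would have constant sign and modulus at least $\log\log(1/\e)$, which is incompatible with convergence.

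Let $\lambda$ belong to the residual set $\bigcap_j(O_j^+\cap O_j^-)$. Suppose that~\eqref{e:main} holds at $\lambda$. The function $N(\lambda-\e v_0;0)$ is analytic near $\e=0$. Hence either $\Theta(\lambda,\e)$ is bounded as $\e\to0$, or $|\Theta(\lambda,\e)|\ge c\log(1/\e)$ for all small $\e$. The sets $O_j^+$ exclude the first possibility, and the sets $O_j^-$ exclude the second.
\end{proof}

\appendix

\section{Computation of the second order term}\label{a:second}

The functions below are, up to a constant factor, the derivatives in energy of the classical Lindhard response function. For $\lambda,\theta>0$, put
$$
\Psi_2(\lambda,\theta):=\frac{1_{\{4\lambda<\theta^2\}}}{4\pi\theta\sqrt{\theta^2-4\lambda}},\qquad
\Psi_3(\lambda,\theta):=\frac1{16\pi^2\theta}\log\Big|\frac{\theta+2\sqrt\lambda}{\theta-2\sqrt\lambda}\Big| .
$$

\begin{lemma}\label{l:second}
Let $d\in\{2,3\}$ and let $V$ satisfy~\eqref{e:V}. As $\e\to0$, the function~\eqref{e:Theta} converges in $\mc D'((0,\infty))$ to
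$$
\Theta_0(\lambda):=\sum_{n\ne0}|v_n|^2\,\Psi_d(\lambda,|\omega n|).
$$
\end{lemma}

\begin{proof}
The coefficient $v_0$ only translates $\lambda$ by $\e v_0$, so we assume that $v_0=0$. For $z$ in a bounded set, the identity $(1+|\xi|^2)\be_0=(h+1-\e W)\be_0$ gives
$$
\|(h-z)^{-1}\be_0\|\le C(1+|\xi|^2)^{-1}|\Im z|^{-1}.
$$
Hence $|\partial_\e^pm|\le C(1+|\xi|^2)^{-2}|\Im z|^{-p-1}$ for $p=2,3$. For $f\in C_c^\infty(\R)$, the Helffer--Sj\"ostrand formula then gives
$$
\int f\,d\mu_{\xi,\e}=f(D_0)+\e^2\sum_{n\ne0}|v_n|^2f[D_0,D_0,D_n]+O\big(\e^3(1+|\xi|^2)^{-2}\big).
$$
Here the square brackets denote divided differences, and these are $O((1+|\xi|^2)^{-2})$ uniformly in $n$. Since $d\le3$, we may integrate term by term in $\xi$.

The substitution $\xi\mapsto-\xi-\omega n$ exchanges $D_0$ and $D_n$. Also,
$$
f[s,s,t]+f[t,t,s]=\int_0^1f''((1-u)s+ut)\,du .
$$
Completing the square in $\xi$, we obtain
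$$
\int f[D_0,D_0,D_n]\,d\xi=\frac12\int_0^1\!\!\int f''\big(|\xi|^2+u(1-u)|\omega n|^2\big)\,d\xi\,du .
$$
Given $\phi\in C_c^\infty((0,\infty))$, choose $f$ with $f(t)=\int_t^\infty\phi$ for $t\ge-1$. Then $\int f\,dN=\int\phi N\,d\lambda$. Writing $N_0=N(\cdot\,;0)$, we conclude from~\eqref{e:N} that the limit exists and equals
$$
\frac12\sum_{n\ne0}|v_n|^2\int_0^1N_0''\big(\lambda-u(1-u)|\omega n|^2\big)\,du .
$$
For $d=2$, $N_0''$ is $(4\pi)^{-1}$ times the Dirac mass at $0$. For $d=3$, it is $(8\pi^2)^{-1}\lambda_+^{-1/2}$. Integration in $u$ gives $\Psi_2$ and $\Psi_3$.
\end{proof}

\end{document}
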